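\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Pic}{Pic}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[A numerical criterion for semiampleness]{A numerical criterion for semiampleness in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

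\begin{document}

\begin{abstract}
We give necessary and sufficient conditions for a nef class on a proper scheme over an excellent base to define a contraction. Away from characteristic zero they involve intersection numbers only. We deduce a characterisation of semiample line bundles, which is numerical over $\overline{\bF}_p$ and, apart from the generic fibre, over $\bZ$. Along the way, we determine when contractions descend along proper surjective maps.
\end{abstract}

\maketitle

\section{Introduction}

This article continues the study of semiampleness outside characteristic zero undertaken in \cite{Kee99,Kee03,CT20,Wit22,Wit21}. We first describe our criterion. The descent theorem on which it rests is discussed in Subsection \ref{ss:descent-intro}.

The Nakai--Moishezon criterion reads ampleness off intersection numbers. In characteristic zero nothing of this kind holds for semiampleness, which depends on the infinitesimal neighbourhoods of the subvarieties to be contracted. Keel discovered that the Frobenius morphism removes this dependence in positive characteristic: a nef line bundle is semiample once it is so on its reduced exceptional locus (\cite{Kee99}). Witaszek extended this to mixed characteristic (\cite{Wit22}). These results led to the following theorem, in which $X_{\bQ} = X \times_{\Spec \bZ} \Spec \bQ$.

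\begin{theorem}[{\cite[Theorem 1.1]{CT20}, \cite[Theorem 1.2]{Wit21}}] \label{thm:CTW}
Let $X$ be a scheme proper over an excellent scheme $S$. A line bundle on $X$ is relatively semiample if and only if it is so on $X_{\bQ}$ and on every fibre of positive characteristic.
\end{theorem}

Both theorems move the problem to a subscheme without solving it there. Keel's theorem is empty for a line bundle which is not big, and Theorem \ref{thm:CTW} is empty over a field. Our goal is a criterion whose hypotheses in positive characteristic assume no contraction to exist.

Let $L$ be a nef class on a proper scheme over an algebraically closed field. Call a subvariety $V$ \emph{null} if $L^{\dim V}\cdot V=0$. Call a closed subset \emph{$L$-trivial} if every curve in it is null. A \emph{block} is a maximal connected $L$-trivial closed subset. Consider the following two conditions.
\begin{enumerate}
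\item[(N1)] For every null subvariety $V$, a general closed point of $V$ lies on a null curve contained in $V$.
\item[(N2)] Every closed point lies in a block.
\end{enumerate}
Following Keel, we say that $L$ is \emph{endowed with a map} (EWM) if some morphism to a proper algebraic space contracts exactly the null subvarieties; see Definition \ref{def:ewm}. The two conditions are necessary for this, and we show that they are the only obstructions.

\begin{theorem} \label{thm:main}
Let $X$ be a scheme proper over an excellent scheme $S$ and let $L \in \Pic(X)\otimes \bR$ be relatively nef. Then $L$ is EWM if and only if $L|_{X_{\bQ}}$ is EWM and {\rm (N1)}, {\rm (N2)} hold on every geometric fibre of positive characteristic.
\end{theorem}

\begin{theorem} \label{thm:semiample}
Let $X$ be a scheme proper over an excellent scheme $S$ and let $L$ be a relatively nef line bundle. Then $L$ is relatively semiample if and only if $L|_{X_{\bQ}}$ is so and every geometric fibre of positive characteristic satisfies {\rm (N1)}, {\rm (N2)}, and
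\begin{enumerate}
\item[(T)] $L$ is torsion on every block, taken with its reduced structure.
\end{enumerate}
Condition {\rm (T)} may be omitted if the residue fields of $S$ of positive characteristic are algebraic over their prime fields, for example if $S$ is the spectrum of $\bZ$, $\bZ_p$, or $\overline{\bF}_p$.
\end{theorem}

\noindent Geometric fibres are taken over arbitrary algebraically closed fields. Theorem \ref{thm:semiample} contains Theorem \ref{thm:CTW}, since a semiample line bundle satisfies the three conditions. In the same way, Theorem \ref{thm:main} gives a fibrewise statement for contractions which need not be projective.

\begin{corollary} \label{cor:fibrewise}
In the setting of Theorem \ref{thm:main}, $L$ is EWM if and only if it is EWM on $X_{\bQ}$ and on every fibre of positive characteristic.
\end{corollary}

None of the hypotheses is redundant. A strictly nef line bundle of square zero on a surface, as in \cite{MS95}, satisfies (N2) and (T) but not (N1). Condition (N1) also fails in Totaro's examples over $\overline{\bF}_p$ (\cite{Tot09}). If $P$ is a line bundle of degree zero and infinite order on a nodal cubic, then $P$ fails only (T). The bundle $\cO(1)$ on $\bP(\cO\oplus P)$ satisfies (N1), but its null curves form infinite chains, so (N2) fails. In characteristic zero, Keel's example on the square of a curve (\cite[Section 3]{Kee99}) satisfies all three conditions and is not semiample.

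We should say what the criterion does not achieve. The main open problem in this area is the abundance conjecture; see \cite{BWX26} for threefolds. Theorem \ref{thm:semiample} turns abundance over $\overline{\bF}_p$ into the statements (N1) and (N2) about $K_X$-trivial curves, but we have not been able to prove these statements.\\

The proof of Theorem \ref{thm:main} is a Noetherian induction on $X$. If $X$ is integral and $L$ is big, Keel's theorem reduces the problem to a proper closed subset. If $L$ is not big, (N1) provides a covering family of null curves. Each of them meets the complement $H$ of an affine open subset, and on the total space of the family $L$ is numerically a pullback from $H$. In both cases we obtain a contraction on a proper cover of $X$. Unlike the arguments of \cite{CT20,Wit21}, this reduction needs neither sections of $L$ nor regular alterations. The use of the Hodge index theorem along families of null curves goes back to the theory of nef reductions (\cite{BCE02}, see also \cite{Leh11}).

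\subsection{Descent for contractions} \label{ss:descent-intro}

It remains to return from the cover to $X$. Condition (N2) is exactly what is needed for this.

\begin{theorem} \label{thm:descent}
Let $g\colon X'\to X$ be a surjective morphism of schemes proper over an excellent scheme $S$. Let $L$ be a line bundle on $X$ such that $g^*L$ is nef and EWM. Then $L$ is EWM if and only if $L|_{X_{\bQ}}$ is EWM and {\rm (N2)} holds on every geometric fibre of $X$ of positive characteristic.
\end{theorem}

\noindent The closest earlier result is due to Keel (\cite{Kee03}). He showed that for projective schemes over $\overline{\bF}_p$, descent of semiampleness is governed by a boundedness condition on chains of null curves. Condition (N2) is a variant of his, and the last assertion of Theorem \ref{thm:semiample} follows his idea that gluing data over $\overline{\bF}_p$ are torsion. Our construction of the contraction as a quotient follows \cite{CT20} and \cite[Subsection 4.3]{Wit21}. There, finiteness of the equivalence relation comes from contractions which are assumed to exist on the fibres. We obtain it from (N2) by compactness. To pass from Theorem \ref{thm:main} to Theorem \ref{thm:semiample} we use Witaszek's descent theorem for line bundles, which builds on \cite{BS17}.

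\section{Preliminaries}

Throughout, $S$ is an excellent, in particular Noetherian, scheme and $\pi\colon X\to S$ is a proper morphism of schemes. A \emph{geometric fibre} is a base change $X_{\Omega}$ along $\Spec\Omega\to S$, where $\Omega$ is any algebraically closed field. Subvarieties and curves are integral and closed. A \emph{class} is an element of $\Pic(X)\otimes\bR$.

Positivity is always relative to $S$. A class is \emph{nef} if it has non-negative degree on every curve in every geometric fibre. We write $L\equiv L'$ if $L$ and $L'$ have the same degree on all such curves. Numerically equivalent classes have the same null subvarieties.

The union of two connected $L$-trivial closed subsets which meet is again connected and $L$-trivial. Hence a block contains every connected $L$-trivial closed subset which meets it, and distinct blocks are disjoint.

Conditions (N1) and (N2) pass to any closed subscheme $X_1 \subseteq X$. This is clear for (N1). For (N2), note that if $C$ is a block of $X_\Omega$, then the connected components of $C\cap X_{1,\Omega}$ are blocks of $X_{1,\Omega}$.

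\subsection{Associated maps}

\begin{definition} \label{def:ewm}
Let $L$ be a nef class. An $S$-morphism $f\colon X\to Y$ to an algebraic space proper over $S$ is \emph{associated to $L$} if a subvariety $V$ of a geometric fibre satisfies $\dim f(V)<\dim V$ exactly when it is null. We say that $L$ is \emph{EWM} if such an $f$ exists.
\end{definition}

In \cite{Kee99,Wit22,Wit21} the condition is imposed on integral closed subschemes of $X$, which amounts to testing it on subvarieties of the ordinary fibres $X_s$. The two definitions agree. Indeed, the condition is unaffected by passing from $k(s)$ to $\overline{k(s)}$. A subvariety over a larger field spreads out to a flat family of subvarieties over a $\overline{k(s)}$-variety. A general closed member of this family has the same intersection number and an image of the same dimension.

\begin{lemma} \label{lem:associated}
Let $f\colon X\to Y$ be associated to a nef class $L$.
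\begin{enumerate}
\item If $g\colon X'\to X$ is proper, then $f\circ g$ is associated to every class numerically equivalent to $g^*L$.
\item A closed subset of $X_\Omega$ is $L$-trivial if and only if its image in $Y_\Omega$ is finite. The blocks are the connected components of the fibres of $f$ over points of $Y(\Omega)$.
\item Conditions {\rm (N1)} and {\rm (N2)} hold on every geometric fibre.
\item If $f_*\cO_X=\cO_Y$, then every map $f'\colon X\to Y'$ associated to $L$ factors as $f$ followed by a finite morphism $Y\to Y'$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the projection formula, $V\subseteq X'_\Omega$ is null if and only if either $\dim g(V)<\dim V$ or $g(V)$ is null. This gives (1). A closed subset has infinite image if and only if it contains a curve which is not contracted. This gives (2), and hence (N2). If $V$ is null, then the fibres of $V\to f(V)$ have positive dimension at each point, which gives (N1).

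For (4), let $Y''$ be the scheme theoretic image of $X$ in $Y\times_S Y'$. By (2), it is finite over $Y$ and over $Y'$. Its structure sheaf is an $\cO_Y$-subalgebra of $f_*\cO_X=\cO_Y$, so $Y''\simeq Y$.
\end{proof}

By Stein factorisation, an EWM class has an associated map with $f_*\cO_X=\cO_Y$. By (4) this map is unique. In particular, being EWM is local on $S$.

\subsection{Recollection of results of Keel and Witaszek}

For a nef line bundle $L$, let $\bE(L)$ be the closure of the union of the integral closed subschemes of $X$ on which $L$ is not relatively big, with its reduced structure.

\begin{theorem}[{\cite[Theorem 6.1]{Wit22}, extending \cite{Kee99}}] \label{thm:keel}
Suppose that $X$ is projective over $S$. A nef line bundle $L$ is semiample (respectively EWM) if and only if $L|_{\bE(L)}$ and $L|_{X_{\bQ}}$ are.
\end{theorem}

\begin{theorem}[{\cite[Theorem 2.22]{Wit21}}] \label{thm:uh}
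Let $u\colon X^*\to X$ be a finite universal homeomorphism. A nef line bundle $L$ on $X$ is EWM if and only if $u^*L$ and $L|_{X_{\bQ}}$ are.
\end{theorem}

\begin{theorem}[{\cite[Proposition 4.3]{Wit21}}] \label{thm:trivial}
Let $f\colon X\to Y$ be a proper morphism from a scheme to an excellent algebraic space with $f_*\cO_X=\cO_Y$, and let $L$ be a line bundle on $X$. Suppose that a positive power of $L|_{X_{\bQ}}$ descends to $Y_{\bQ}$ and that $L$ is torsion on every fibre of $f$ of positive characteristic. Then a positive power of $L$ descends to $Y$.
\end{theorem}

We also use the fact that in characteristic $p$ the kernel of the pullback on Picard groups along a finite universal homeomorphism is killed by a power of $p$. This holds because a power of Frobenius factors through such a map (cf.\ \cite[Lemma 1.4]{Kee99}).

\subsection{Quotients by finite equivalence relations}

Let $Z$ be a separated algebraic space of finite type over $S$. A reduced closed subspace $R\subseteq Z\times_S Z$ is a \emph{finite equivalence relation} if both projections $R\to Z$ are finite and $R(\Omega)$ is an equivalence relation on $Z(\Omega)$ for every geometric point $\Spec\Omega\to S$. A \emph{geometric quotient} is a finite categorical quotient $Z\to Q$, with $Q$ a separated algebraic space of finite type over the base, whose fibres on geometric points are the equivalence classes.

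\begin{theorem} \label{thm:quotient}
Let $R$ be a finite equivalence relation on $Z$. Suppose that there is a finite morphism $Z_{\bQ}\to Y_{\bQ}$ of algebraic spaces over $S_{\bQ}$ whose compositions with the two projections of $R_{\bQ}$ agree. Then the geometric quotient $Z/R$ exists.
\end{theorem}

\begin{proof}
The quotient $Z_{\bQ}/R_{\bQ}$ exists by \cite[Lemma 17]{Kol12}. By \cite[Theorem 1.4]{Wit22}, this implies that $Z/R$ exists. Both statements are recalled in \cite[Proposition 2.26 and Theorem 2.27]{Wit21}.
\end{proof}

The next lemma shows that finiteness of a generated relation can be checked one class at a time.

\begin{lemma} \label{lem:closure}
Let $Z$ be an algebraic space proper over $S$ and let $R\subseteq Z\times_S Z$ be a closed subset which is symmetric and contains the diagonal. Suppose that for every geometric point $\Spec\Omega\to S$ the equivalence relation on $Z(\Omega)$ generated by $R(\Omega)$ has finite classes. Then these generated relations are the geometric points of a finite equivalence relation $\overline R$.
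\end{lemma}

\begin{proof}
Let $R_n\subseteq Z\times_S Z$ be the locus of pairs joined by a chain of at most $n$ steps in $R$. It is the image of the $n$-fold fibre product $R\times_Z\dots\times_Z R$, so it is closed. Set
\[
U_n=|Z|\setminus \mathrm{pr}_1(R_{n+1}\setminus R_n).
\]
This set is constructible by Chevalley's theorem. A geometric point $z$ lies over $U_n$ exactly when every point reachable from $z$ in $n+1$ steps is reachable in $n$ steps. In that case the whole class of $z$ is reachable in $n$ steps. Hence $U_n\subseteq U_{n+1}$.

As the classes are finite, the sets $U_n$ cover $|Z|$. The constructible topology on $|Z|$ is compact, so $U_n=|Z|$ for some $n$. Then $\overline R=R_n$, with its reduced structure, has the required geometric points. Its projections are proper with finite fibres, and so they are finite.
\end{proof}

\section{Contractions and proper covers}

In this section we prove Theorem \ref{thm:descent}.

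\begin{proof}[Proof of Theorem \ref{thm:descent}]
Since $g$ is surjective, $L$ is nef. The conditions are necessary by Lemma \ref{lem:associated}. Assume that they hold. By Lemma \ref{lem:associated}(3), condition (N2) then holds on the geometric fibres of characteristic zero as well.

Let $h\colon X'\to Z$ be the map associated to $g^*L$ with $h_*\cO_{X'}=\cO_Z$. It is surjective with geometrically connected fibres. Let $R\subseteq Z\times_S Z$ be the image of $X'\times_X X'$. This is a closed symmetric subset containing the diagonal.

\medskip
\noindent\emph{Step 1: $R$ generates a finite equivalence relation $\overline R$.} Fix a geometric point $\Spec\Omega\to S$. For $z\in Z(\Omega)$, the closed set $g(h^{-1}(z))$ is connected and $L$-trivial. By (N2) it lies in a unique block $C(z)$. If $(z,z')\in R(\Omega)$, then $g(h^{-1}(z))$ meets $g(h^{-1}(z'))$, and so $C(z)=C(z')$. Therefore the class of $z$ is contained in $h(g^{-1}(C(z)))$. Since $g^{-1}(C(z))$ is $g^*L$-trivial, this set is finite by Lemma \ref{lem:associated}(2). Now apply Lemma \ref{lem:closure}.

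\medskip
\noindent\emph{Step 2: the quotient $Z/\overline R$ exists.} Let $f_{\bQ}\colon X_{\bQ}\to Y_{\bQ}$ be associated to $L|_{X_{\bQ}}$. By Lemma \ref{lem:associated}(1) and (4), there is a finite map $\nu\colon Z_{\bQ}\to Y_{\bQ}$ with $\nu\circ h_{\bQ}=f_{\bQ}\circ g_{\bQ}$. It identifies geometric points related by $R$, and hence those related by $\overline R$. As $\overline R_{\bQ}$ is reduced and $Y_{\bQ}$ is separated, the two maps $\overline R_{\bQ}\to Y_{\bQ}$ agree. Theorem \ref{thm:quotient} gives a geometric quotient $q\colon Z\to Q$. The space $Q$ is proper over $S$, being the image of $Z$.

\medskip
\noindent\emph{Step 3: conclusion.} Let $X^*\subseteq X\times_S Q$ be the image of $(g,q\circ h)$, with its reduced structure. The projection $u\colon X^*\to X$ is proper and surjective. It is injective on geometric points, because two points of $X'$ with the same image in $X$ have $R$-related images in $Z$. Thus $u$ is a finite universal homeomorphism, and $X^*$ is a scheme.

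We check that $X^*\to Q$ is associated to $u^*L$. Given a subvariety $V\subseteq X^*_\Omega$, choose a subvariety $V'\subseteq X'_\Omega$ which is generically finite and surjective over $V$. Then $V$ is null if and only if $V'$ is null, that is, if and only if $h$ contracts $V'$. Since $q$ is finite, this happens exactly when $X^*\to Q$ contracts $V$. Hence $u^*L$ is EWM, and so is $L$ by Theorem \ref{thm:uh}.
\end{proof}

\section{The proof of the main theorems}

We first prove a statement which reduces questions about $L$ to a proper closed subset. We then apply it three times: to line bundles, to real classes, and to semiampleness over $\overline{\bF}_p$.

\subsection{Reduction to a closed subset}

\begin{lemma} \label{lem:hodge}
Let $h\colon W\to B$ be a morphism of schemes proper over $S$, with a section $\sigma$, and let $M$ be a nef class on $W$. Suppose that the geometric fibres of $h$ are connected, $M$-trivial, and of pure dimension one. Then $M\equiv h^*\sigma^*M$.
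\end{lemma}

\begin{proof}
We may assume that $S=\Spec\Omega$. Let $T$ be the normalisation of a curve in $W$. Base changing along $T\to W\to B$, we may assume that $B=T$ is a smooth projective curve. We must then show that $M$ has the same degree on any two sections of $h$.

Let $F$ be the pullback of a point of $T$. For a curve $\Gamma\subseteq W$ dominating $T$, put
\[
\mu(\Gamma)=\frac{M\cdot\Gamma}{F\cdot\Gamma}.
\]
Let $\Sigma$ be an irreducible component of $W$ dominating $T$. It is a surface. On a smooth projective resolution of $\Sigma$ we have
\[
F\not\equiv 0,\qquad F^2=0,\qquad M\cdot F=0,\qquad M^2\geq 0.
\]
By the Hodge index theorem, $M\equiv cF$ there for some $c\in\bR$. Hence $\mu(\Gamma)=c$ for every $\Gamma\subseteq\Sigma$ dominating $T$.

The generic fibre of $h$ is connected. So any two such components are joined by a chain of components in which neighbours share a curve dominating $T$. Thus $\mu$ is constant. As $F$ has degree one on every section, the lemma follows.
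\end{proof}

\begin{proposition} \label{prop:reduction}
Suppose that $S$ is affine and $X$ is integral. Let $L$ be a nef class satisfying {\rm (N1)} on all geometric fibres. Then there exist a proper surjective morphism $g\colon W\to X$ and a reduced closed subscheme $H\subsetneq X$ for which one of the following holds.
\begin{enumerate}
\item[(A)] $W$ is projective over $S$ and $g^*L=A+E$, where $A$ is an ample class and $E$ is a non-negative combination of effective Cartier divisors with $g(\Supp E)\subseteq H$.
\item[(B)] There is an $S$-morphism $r\colon W\to H$ with $g^*L\equiv r^*(L|_H)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Replacing $S$ by the image of $X$, we may assume that $S$ is integral and $\pi$ is surjective. Let $\eta\in S$ be the generic point and let $d=\dim X_\eta$.

\medskip
\noindent\emph{Case 1: $L^d\cdot X_\eta>0$.} By Chow's lemma there is a proper birational morphism $g\colon W\to X$ with $W$ integral and projective over $S$. The class $g^*L$ is nef with positive top self-intersection on $W_\eta$, so it is big there. Bigness is an open condition. Hence $g^*L$ is a positive real combination of line bundles $B_i$ which are big on $W_\eta$.

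Fix an ample line bundle $A_0$ on $W$. By Kodaira's lemma, $B_i^m\otimes A_0^{-1}$ has a non-zero section on $W_\eta$ for some $m>0$. Since $S$ is affine, it also has one on $W$. Combining these sections gives $g^*L=A+E$ as in (A). Take $H=g(\Supp E)$, which is a proper closed subset because $g$ is birational.

\medskip
\noindent\emph{Case 2: $L^d\cdot X_\eta=0$.} Let $H$ be the complement of a non-empty affine open subset of $X$. Choose an algebraically closed field $\Omega$ of infinite transcendence degree over $k(\eta)$, and an irreducible component $V$ of $X_\Omega$. Then $V$ is null. By (N1), it has a dense open subset $V^\circ$ whose closed points lie on null curves.

Both $V$ and $V^\circ$ are defined over a finitely generated extension $K_0$ of $k(\eta)$ inside $\Omega$. The function field of this model of $V$ embeds into $\Omega$ over $K_0$. This gives a point of $V^\circ(\Omega)$ lying over the generic point of $X$. Let $\Gamma\subseteq X_\Omega$ be a null curve through that point. Being proper, $\Gamma$ is not contained in an affine scheme, so it contains a point $y\in H(\Omega)$.

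The pair $(\Gamma,y)$ is defined over a finitely generated extension $K$ of $k(\eta)$. Write $\Gamma_K\subseteq X_K$ for the resulting geometrically integral curve. Choose an integral scheme $B$, proper over $S$, with function field $K$, and let $W\subseteq X\times_S B$ be the closure of $\Gamma_K$. By successive proper birational modifications of $B$ we arrange that
\begin{itemize}
\item $y$ extends to a morphism $y\colon B\to H$, by taking the closure of its graph;
\item the projection $h\colon W\to B$ is flat, by \cite[Th\'eor\`eme 5.2.2]{RG71};
\item $B$ is normal, using that $S$ is excellent.
\end{itemize}
Each step preserves the previous ones. The graph of $y$ is a section $\sigma$ of $h$. The projection $g\colon W\to X$ is proper and its image contains the generic point, so it is surjective.

By flatness, the geometric fibres of $h$ have pure dimension one and $g^*L$ has degree zero on them. As $L$ is nef, they are $g^*L$-trivial. Since $W$ is integral, $B$ is normal, and $H^0(\Gamma_K,\cO)=K$, we have $h_*\cO_W=\cO_B$. So the fibres are geometrically connected. Lemma \ref{lem:hodge} now gives
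\[
g^*L\equiv h^*\sigma^*g^*L=(y\circ h)^*(L|_H).
\]
This is (B) with $r=y\circ h$.
\end{proof}

We record a standard consequence of the decomposition in (A). Suppose that $A+E$ is nef and that $V$ is a subvariety of a fibre which is not contained in $\Supp E$. Then
\begin{equation} \label{eq:positive}
(A+E)^{\dim V}\cdot V\ \geq\ A^{\dim V}\cdot V\ >\ 0.
\end{equation}

\subsection{The case of line bundles}

\begin{proposition} \label{prop:line-bundles}
Theorem \ref{thm:main} holds when $L$ is a line bundle.
\end{proposition}

\begin{proof}
The conditions are necessary by Lemma \ref{lem:associated}. Assume that they hold. By the same lemma, (N1) and (N2) then hold on all geometric fibres. We may assume that $S$ is affine. The hypotheses pass to closed subschemes, so by Noetherian induction $L$ is EWM on every closed subscheme other than $X$.

By Theorem \ref{thm:descent}, it suffices to find a proper surjective morphism $g$ to $X$ such that $g^*L$ is EWM. If $X$ is not integral, take the disjoint union of its reduced irreducible components. If $X$ is integral, take $g\colon W\to X$ and $H$ from Proposition \ref{prop:reduction}. By induction, $L|_H$ is EWM.

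In case (A), inequality \eqref{eq:positive} shows that $\bE(g^*L)\subseteq\Supp E$. Thus $\bE(g^*L)$ maps to $H$. By Lemma \ref{lem:associated}(1), $g^*L$ is EWM on $\bE(g^*L)$ and on $W_{\bQ}$. So it is EWM by Theorem \ref{thm:keel}.

In case (B), $g^*L$ is EWM by Lemma \ref{lem:associated}(1) applied to $r$.
\end{proof}

\subsection{The case of real classes}

Condition (N1) implies that a real class can be perturbed to a rational one without changing its null subvarieties.

\begin{proposition} \label{prop:rational}
Let $L$ be a nef class satisfying {\rm (N1)} on all geometric fibres. Let $\Lambda\subseteq\Pic(X)\otimes\bQ$ be the smallest subspace with $L\in\Lambda_{\bR}$. Then every $L'\in\Lambda_{\bR}$ sufficiently close to $L$ is nef and has the same null subvarieties as $L$ in every geometric fibre.
\end{proposition}

\begin{proof}
The space $\Lambda$ is finite dimensional. By its minimality, a rational linear form which vanishes on $L$ vanishes on $\Lambda_{\bR}$. This is the only property of $\Lambda$ that we use, so we keep $\Lambda$ fixed when we restrict to subschemes of $X$.

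We may assume that $S$ is affine. By Noetherian induction, we may assume that $X$ is integral and that the statement holds on all its proper closed subschemes. Take $g\colon W\to X$ and $H$ from Proposition \ref{prop:reduction}. Every subvariety of $X_\Omega$ is a generically finite image of a subvariety of $W_\Omega$. So it is enough to show that $g^*L'$ is nef and has the same null subvarieties as $g^*L$.

In case (B), the relation $g^*L\equiv r^*(L|_H)$ says that a collection of rational linear forms, one for each curve, vanish on $L$. Hence $g^*L'\equiv r^*(L'|_H)$ for all $L'\in\Lambda_{\bR}$. The claim follows from the statement for $H$ and the projection formula.

In case (A), we have $g^*L'=A'+E$, where $A'=A+g^*(L'-L)$ is ample for $L'$ close to $L$. On $\Supp E$, which maps to $H$, the class $g^*L'$ is nef and has the same null subvarieties as $g^*L$. It is positive on curves not contained in $\Supp E$, so it is nef on $W$. By \eqref{eq:positive}, all null subvarieties of either class lie in $\Supp E$.
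\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:fibrewise}]
The conditions are necessary by Lemma \ref{lem:associated}. If they hold, then (N1) holds on all geometric fibres. Take a rational $L'$ as in Proposition \ref{prop:rational} and clear denominators. We get a nef line bundle with the same null subvarieties as $L$. Conditions (N1) and (N2), and the notion of an associated map, depend only on the null subvarieties. So the theorem follows from Proposition \ref{prop:line-bundles}. The corollary follows from the theorem and Lemma \ref{lem:associated}(3).
\end{proof}

\subsection{Semiampleness}

\begin{proof}[Proof of Theorem \ref{thm:semiample}, first assertion]
If $L$ is semiample, its semiample fibration is an associated map. The three conditions then follow from Lemma \ref{lem:associated}.

Conversely, assume the conditions. By Theorem \ref{thm:main}, there is an associated map $f\colon X\to Y$ with $f_*\cO_X=\cO_Y$. By uniqueness, $f_{\bQ}$ is the semiample fibration of $L|_{X_{\bQ}}$. So a power of $L|_{X_{\bQ}}$ descends to $Y_{\bQ}$.

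The reduction of a geometric fibre of $f$ is a block. In positive characteristic, $L$ is torsion on this reduction by (T), and hence on the geometric fibre itself. The Picard group of a proper scheme over a field injects into that of any base field extension. So $L$ is torsion on every fibre of $f$ of positive characteristic.

By Theorem \ref{thm:trivial}, $L^m\simeq f^*M$ for some $m>0$ and some line bundle $M$ on $Y$. Every integral closed subspace of a geometric fibre of $Y$ is a generically finite image of a subvariety of $X_\Omega$, which is then not null. Hence $M$ has positive top self-intersection on each such subspace. By the Nakai--Moishezon criterion for algebraic spaces (\cite[Theorem 3.11]{Kol90}), $M$ is ample on all fibres of $Y\to S$. Thus $M$ is relatively ample and $L$ is semiample.
\end{proof}

To prove the second assertion, assume only that $L|_{X_{\bQ}}$ is semiample and that (N1) and (N2) hold. By Theorem \ref{thm:main}, $L$ is EWM. Each geometric fibre of characteristic $p$ is a base change of a fibre over $\overline{\bF}_p$. Condition (T) therefore follows from the next proposition (cf.\ \cite{Kee03}).

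\begin{proposition} \label{prop:finite-field}
Let $X$ be proper over $k=\overline{\bF}_p$. Then every nef line bundle $L$ on $X$ which is EWM is semiample.
\end{proposition}

\begin{proof}
By Noetherian induction, $L$ is semiample on all closed subschemes other than $X$. We first find a proper surjective morphism $g\colon W\to X$ with $g^*L$ semiample. If $X$ is not integral, use its reduced components. Otherwise apply Proposition \ref{prop:reduction}. In case (A), $g^*L$ is semiample by \eqref{eq:positive} and Theorem \ref{thm:keel}. In case (B), we may take $W$ projective by Chow's lemma. Numerically trivial line bundles on $W$ are torsion (\cite[Lemma 2.16]{Kee99}), so $g^*L$ is again semiample.

By the first assertion of Theorem \ref{thm:semiample}, it remains to verify (T). Replacing $L$ by a power, fix an isomorphism $g^*L\simeq h^*A$, where $h\colon W\to Z$ is the semiample fibration. Let $f\colon X\to Y$ be the map associated to $L$ with $f_*\cO_X=\cO_Y$. By Lemma \ref{lem:associated}, $f\circ g=\nu\circ h$ for a finite map $\nu\colon Z\to Y$.Let $N$ bound the number of points in a geometric fibre of $\nu$. For $1\leq n\leq N$, let $P_n\subseteq W^{2n}$ be the closed subscheme of tuples $(w_1,w_1',\dots,w_n,w_n')$ with
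\[
h(w_i)=h(w_i'),\qquad g(w_i')=g(w_{i+1})\qquad (i\in\bZ/n).
\]
Each of these equalities identifies two pullbacks of $g^*L\simeq h^*A$ to $P_n$. Composing the identifications around the cycle gives a unit $u_n\in H^0(P_n,\cO_{P_n})$. This ring is a finite $k$-algebra, so $u_n$ has finite order. Replacing $L$ and $A$ by a common power, we may assume that $u_n=1$ for all $n\leq N$.

Now let $C\subseteq X_\Omega$ be a block. It is the reduced fibre of $f$ over some $y\in Y(\Omega)$. Form a graph whose vertices are the points $z\in\nu^{-1}(y)$. Give it an edge from $h(w)$ to $h(w')$ for each pair $w,w'\in W(\Omega)$ with $g(w)=g(w')\in C$. The graph is connected, because the closed sets $g(h^{-1}(z))$ cover the connected set $C$.

Each edge carries an isomorphism of lines
\[
A_{h(w)}\simeq L_{g(w)}\simeq A_{h(w')},
\]
and the composition around any cycle of length at most $N$ is the identity. Choose non-zero vectors $a_z\in A_z$ which are compatible along a spanning tree. Any other edge closes a cycle of length at most $N$, so the vectors are compatible along every edge.

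The vectors $a_z$ define a nowhere vanishing section of $g^*L$ on $g^{-1}(C)_{\mathrm{red}}$ whose value at $w$ depends only on $g(w)$. Let $C^*$ be the image of this section in the total space of $L|_C$. Then $C^*\to C$ is proper and bijective on $\Omega$-points, so it is a finite universal homeomorphism. The pullback of $L$ to $C^*$ is trivial. Hence $L|_C$ is torsion.
\end{proof}

\begin{remark}
Condition (N1) can also be checked with sections. Let $L$ be a nef line bundle on a proper scheme over $\Omega$. Suppose that every null subvariety $V$ is either $L$-trivial or satisfies $\kappa(V^{\nu},L)\geq 1$, where $V^\nu$ is the normalisation. In the latter case, every point of $V^\nu$ lies on an effective divisor in some $|mL|$, and the components of this divisor are null. By induction on $\dim V$, every point of $V$ lies on a null curve in $V$. In particular, (N1) may be replaced in Theorem \ref{thm:semiample} by the requirement that $L$ be abundant on the normalisation of every subvariety.
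\end{remark}

\end{document}
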